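\documentclass[11pt,oneside]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\begin{document}
\title[Two commuting transformations along $(P(n),P(n))$]{Logarithmic pointwise ergodic theorems for two commuting transformations along $(P(n),P(n))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T,S$ be commuting invertible measure-preserving transformations of a probability space, let $P\in\Z[n]$, and let $f,g$ be bounded. We prove that
\[
\frac1{\log N}\sum_{n=1}^N\frac1n f(T^{P(n)}x)g(S^{P(n)}x)
\]
converges almost everywhere. More precisely, for almost every $x$ the ordinary averages converge once a set of lengths of logarithmic density zero is removed. This is the logarithmic form of Bergelson's question for two commuting transformations with equal polynomial iterates. Convergence of the ordinary averages along all lengths is not obtained.
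\end{abstract}
\maketitle

\section{Introduction}

In 1996 Bergelson \cite{Ber} asked whether, for commuting measure-preserving transformations $T,S$, integer polynomials $P_1,P_2$ and bounded $f,g$, the averages
\begin{equation}\label{bergelson}
\frac1N\sum_{n=1}^Nf(T^{P_1(n)}x)g(S^{P_2(n)}x)
\end{equation}
and their analogues with more functions converge almost everywhere. They converge in norm by a theorem of Walsh \cite{Wal}. Bourgain obtained pointwise convergence when $g=1$ \cite{B89}, and when the polynomials are linear and $S$ is a power of $T$ \cite{B90}. The work of Krause, Mirek and Tao \cite{KMT} and of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} settles the case of distinct degrees.

When the degrees are distinct, only frequencies close to rationals matter. This fails when $P_1=P_2$. Daskalakis \cite{D1} put forward the case $P_1=P_2$, $S=T^{-1}$, of degree at least two, as a model problem in which a sparse orbit meets modulation invariance. He solved its analogue for $\lfloor n^c\rfloor$ with $1<c<23/22$. Related results along sequences close to linear are in \cite{D2,Mou}, and Fornal and Krause \cite{FK} proved double recurrence along the primes. For recent progress on longer linear averages of one transformation see \cite{OA2} and the references there.

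We consider general commuting transformations and polynomials of any degree:
\begin{equation}\label{AN}
A_N(x)=\frac1N\sum_{n=1}^Nf(T^{P(n)}x)g(S^{P(n)}x).
\end{equation}
These averages have more symmetries than modulations. They are unchanged if $(f,g)$ is replaced by $(fu,g\bar u)$, where $|u|=1$ and $u\circ T=u\circ S$. For $P(n)=n$, norm-variation estimates are due to Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST}, and pointwise variation estimates for the corresponding singular integral were recently obtained in \cite{OA1}. For $\deg P\ge2$ we know of no earlier almost everywhere result on \eqref{AN} for general commuting transformations.

\begin{theorem}\label{logthm}
Let $T,S$ be commuting invertible measure-preserving transformations of a probability space $(X,\mathcal B,\mu)$, and let $P\in\Z[n]$. Then for all $f,g\in L^\infty_\mu(X)$ the limit
\[
\lim_{N\to\infty}\frac1{\log N}\sum_{n=1}^N\frac1nf(T^{P(n)}x)g(S^{P(n)}x)
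\]
exists for $\mu$-a.e.\ $x\in X$.
\end{theorem}

This follows from a stronger statement about the averages \eqref{AN} themselves. Write $A_\infty$ for their limit in norm.

\begin{theorem}\label{main}
For every $P\in\Z[n]$ there is $c>0$ such that, with $\varepsilon(N)=\exp(-(\log\log N)^c)$, the following hold in the setting of Theorem~\ref{logthm}.
\begin{enumerate}
\item[(i)] For $\mu$-a.e.\ $x$ there is a set $\mathcal E_x\subseteq\N$ such that
\[
\frac1{\log Y}\sum_{N\in\mathcal E_x,\ N\le Y}\frac1N\lesssim_x\varepsilon(Y)\quad(Y\ge3)
\qquad\text{and}\qquad
\lim_{N\to\infty,\ N\notin\mathcal E_x}A_N(x)=A_\infty(x).
\]
\item[(ii)] If $\sum_j\varepsilon(N_j)<\infty$, then $A_{N_j}\to A_\infty$ almost everywhere.
\end{enumerate}
\end{theorem}

The sequence in (ii) does not depend on the system, although there is no rate of convergence in norm. Passing to powers of $T$ and $S$, both theorems cover \eqref{bergelson} whenever $P_1-P_1(0)$ and $P_2-P_2(0)$ are linearly dependent. In particular they contain the logarithmic form of the model problem of \cite{D1}. H\"older's inequality and Bourgain's maximal theorem \cite{B89} extend Theorem~\ref{logthm} to $f\in L^{p_1}_\mu$ and $g\in L^{p_2}_\mu$ with $1/p_1+1/p_2<1$.

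We do not prove that $\mathcal E_x$ can be taken finite. The reason is explained at the end of Section~\ref{reduction}. The case $P(n)=n$ is needed as an ingredient, and we include a proof of it, but our claim of novelty concerns $\deg P\ge2$.

\subsection{Strategy}
In Section~\ref{reduction} we replace $A_N$ by a model $A_N^W$, in which $P(n)$ keeps its distribution modulo $W$ and is otherwise spread out smoothly. Highly divisible moduli were used in this way by Bourgain \cite{B88}. In Section~\ref{box} we bound the error at a single scale, using the inverse theorem of Kravitz, Kuca and Leng \cite{KKL}.

The main difficulty is that $W$ must grow with $N$, and the distribution of $P$ modulo $W$ becomes singular as it does. We need a maximal inequality for the difference of two models which has a gain and is uniform in the moduli. There are no frequencies with which to organize such an estimate, so we proceed differently.

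In Section~\ref{decomp} we show that a linear average for two commuting transformations can be approximated, at all scales at once, by boundedly many martingales whose coefficients depend on only one of the two functions. The construction uses greedy approximation as in \cite{FrK,TTV}, and layers of stopping times reminiscent of the appendix to \cite{B89}. In Section~\ref{schatten} we apply it in each residue class. What remains is a matrix-valued martingale, indexed by residues, whose rows are stopped at different times. Non-commutative martingale inequalities show that this stopping preserves the single-scale gain. Section~\ref{concl} transfers these estimates to $X$.

\subsection{Notation}
We write $[N]=\{1,\dots,N\}$ and $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$. The symbol $\E$ denotes a uniform average. The positive constants $c,C$ and the constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $P$, and may change from line to line. For $Q\ge2$ let $W_Q=\operatorname{lcm}(1,\dots,Q)$, so that $Q\le W_Q\le3^Q$. A matrix $K(a,r)$ acts on $L^2$ of the uniform probability measure by $Kv(a)=\E_rK(a,r)v(r)$, and $\|K\|_{S^p}$ is the $\ell^p$ norm of its singular values.

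\section{Main reduction}\label{reduction}

We may assume that $P$ has degree $d\ge1$. Replacing $(T,S,P)$ by $(T^{-1},S^{-1},-P)$ if necessary, we assume that its leading coefficient $\beta$ is positive. By linearity we take $f,g$ real with $|f|,|g|\le1$. For $z\in X$ put
\[
\phi_z(m)=f(T^mz)g(S^mz).
\]
Let $\sigma_N$ be the distribution of $P(n)$ for $n$ uniform in $[N]$, so that $A_N(z)=\sum_m\sigma_N(m)\phi_z(m)$. For $W\in\N$ define
\[
\rho_W(m)=\#\{r\bmod W:P(r)\equiv m\},\qquad
\kappa_N(m)=\big|\{t\in[0,1]:m\le\beta N^dt^d<m+1\}\big|,
\]
\[
\sigma_N^W=\rho_W\kappa_N,\qquad A_N^W(z)=\sum_m\sigma_N^W(m)\phi_z(m).
\]
The function $\rho_W$ is $W$-periodic, has mean one, and is at most $W$. The probability vector $\kappa_N$ is supported on $m\ge0$, is nonincreasing there, and has $\kappa_N(0)\le1/N$. Hence, if $\kappa'$ is a translate of $\kappa_N$ by at most $W$, or is obtained by averaging $\kappa_N$ over the blocks $[iW,(i+1)W)$, then
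\begin{equation}\label{smooth}
\sum_m\rho_W(m)|\kappa_N(m)-\kappa'(m)|\lesssim W^2/N.
\end{equation}
In particular, the masses which $\sigma_N^W$ and $\kappa_N$ give to an interval differ by $O(W^2/N)$.

The theorems follow from three propositions.

\begin{proposition}\label{compare}
If $W=W_Q$ and $N\ge W^4$, then $\|A_N-A_N^W\|_{L^1_\mu}\lesssim\exp(-(\log Q)^c)$.
\end{proposition}

\begin{proposition}\label{maximal}
If $W=W_Q$ and $V$ is any multiple of $W$, then
\[
\Big\|\sup_{N\ge V^4}|A_N^V-A_N^W|\Big\|_{L^1_\mu}\lesssim(\log Q)^{-c}.
\]
\end{proposition}

\begin{proposition}\label{fixed}
For every fixed $W$, the averages $A_N^W$ converge almost everywhere.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{logthm} and \ref{main}, assuming the propositions]
Let $Q_i=2^{2^i}$ and $V_i=W_{Q_i}$. Put $\widetilde A_N=A_N^{V_i}$ for $V_i^4\le N<V_{i+1}^4$. By Proposition~\ref{maximal}, the functions
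\[
\Omega_i=\sup_{N\ge V_{i+1}^4}|A_N^{V_{i+1}}-A_N^{V_i}|
\]
satisfy $\sum_i\Omega_i<\infty$ almost everywhere. For $N\ge V_i^4$ we have $|\widetilde A_N-A_N^{V_i}|\le\sum_{l\ge i}\Omega_l$. Together with Proposition~\ref{fixed}, this shows that $\widetilde A_N$ converges almost everywhere.

If $N<V_{i+1}^4$, then $\log N\le5Q_i^2$. So, for a suitable exponent $c$ in the definition of $\varepsilon(N)$, Proposition~\ref{compare} gives
\[
\|A_N-\widetilde A_N\|_{L^1_\mu}\lesssim\varepsilon(N)^4
\]
for large $N$. This identifies the limit of $\widetilde A_N$ with $A_\infty$ and proves (ii). It also shows that
\[
\sum_N\frac{|A_N(x)-\widetilde A_N(x)|}{\varepsilon(N)^2N\log N}<\infty\quad\text{for $\mu$-a.e.\ $x$.}
\]
Take $\mathcal E_x=\{N:|A_N(x)-\widetilde A_N(x)|>\varepsilon(N)\}$. Then $\sum_{N\in\mathcal E_x}(\varepsilon(N)N\log N)^{-1}<\infty$. Since $\varepsilon(N)\log N$ is eventually increasing, (i) follows.

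Finally, summation by parts gives $\sum_{n\le N}\phi_x(P(n))/n=A_N(x)+\sum_{M<N}A_M(x)/(M+1)$. Thus (i) implies Theorem~\ref{logthm}.
\end{proof}

The exceptional lengths come only from the last comparison. At length $N$ the modulus can contain all primes only up to about $\log N$. Take $P(n)=n^2$, $g=1$, and let $f$ be the Legendre symbol on $\Z/\ell\Z$ for a prime $\ell\in(Q,2Q]$. Then $|A_N-A_N^{W_Q}|$ is close to $1$ on a set of measure $1/\ell$. So no single-scale bound of this kind can be summed over all dyadic lengths, and removing $\mathcal E_x$ requires a further multi-scale estimate.

\section{Box norm bounds}\label{box}

Let $H=\beta N^d$. In this section $F_0,F_1,F_2\colon\Z^2\to\mathbb C$ are bounded by one and supported in $[0,H)^2$. For a finitely supported $\sigma\colon\Z\to\mathbb R$ put
\[
\Lambda_\sigma(F_0,F_1,F_2)=H^{-2}\sum_{x,y,m}\sigma(m)F_0(x,y)F_1(x+m,y)F_2(x,y+m),
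\]
\[
\|F\|_\Box=\sup_{|b_1|,|b_2|\le1}H^{-2}\Big|\sum_{x,y}F(x,y)b_1(x)b_2(x+y)\Big|.
\]
We use the following result. Its authors average over $0\le n<N$, which changes $\Lambda_{\sigma_N}$ by $O(1/N)$.

\begin{theorem}[{\cite[Theorem 1.2]{KKL}}]\label{kkl}
Let $0<\delta<1/10$ and $N\ge\exp(\log^C(1/\delta))$. If $|\Lambda_{\sigma_N}(F_0,F_1,F_2)|\ge\delta$, then $\|F_2\|_\Box\ge\exp(-\log^C(1/\delta))$.
\end{theorem}

The model satisfies the same estimate with no loss in $W$, because it is a rescaled limit of true polynomial averages.

\begin{lemma}\label{control}
There is $c>0$ with the following property. Let $Q$ be large, $W=W_Q$, $N\ge W^4$ and $\delta=\exp(-(\log Q)^c)$. If $\sigma\in\{\sigma_N,\sigma_N^W\}$ and $|\Lambda_\sigma(F_0,F_1,F_2)|\ge\delta^2/6$, then $\|F_2\|_\Box\ge\exp(-\sqrt{\log Q})$.
\end{lemma}

\begin{proof}
For $\sigma_N$ this is Theorem~\ref{kkl}, so let $\sigma=\sigma_N^W$. Take a large $\lambda\equiv1\pmod W$ and put $U=\lambda^d$. Every integer $\tilde x$ is uniquely of the form
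\[
\tilde x=U\pi(\tilde x)+Wu(\tilde x),\qquad \pi(\tilde x)\in\Z,\quad 0\le u(\tilde x)<U.
\]
Equivalently, $\pi(\tilde x)=x$ exactly when $\tilde x\equiv x\pmod W$ and $\tilde x/U\in[x,x+W)$.

Let $\epsilon$ be a small constant multiple of $\delta^2$. On $[0,UH)^2$ define $\widetilde F_i(\tilde x,\tilde y)=F_i(\pi(\tilde x),\pi(\tilde y))$, except that $\widetilde F_0$ is set to zero unless $u(\tilde x),u(\tilde y)<\epsilon U$. The restriction to $[0,UH)^2$ affects only points of $[0,H)^2$ with a coordinate in $[H-W,H)$.

Let $n$ be uniform in $[\lambda N]$ and let $\lambda\to\infty$. Then $P(n)/U$ and $n\bmod W$ become independent, and the first converges in law to $Ht^d$ with $t$ uniform in $[0,1]$. So the law of $\pi(P(n))$ tends to
\[
m\mapsto\rho_W(m)\,\E_{0\le i<W}\kappa_N(m+i),
\]
which is within $O(W^2/N)$ of $\sigma_N^W$ in $\ell^1$ by \eqref{smooth}. Since $Ht^d$ has a nonincreasing density, the probability that $u(P(n))\ge(1-\epsilon)U$ is at most $\epsilon+W/N+o(1)$. Outside this event, $\pi(\tilde x+P(n))=\pi(\tilde x)+\pi(P(n))$ whenever $u(\tilde x)<\epsilon U$. Therefore
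\[
\Lambda_{\sigma_{\lambda N}}(\widetilde F_0,\widetilde F_1,\widetilde F_2)=\epsilon^2\big(\Lambda_{\sigma_N^W}(F_0,F_1,F_2)+O(\epsilon+W^2/N)\big)+o(1),
\]
where the left side is normalized by $(UH)^{-2}$. This is $\gtrsim\delta^6$ in absolute value. If $c$ is small, Theorem~\ref{kkl} gives $\|\widetilde F_2\|_\Box\ge2\exp(-\sqrt{\log Q})$.

When $u(\tilde x)$ and $u(\tilde y)$ are fixed, $\tilde x$ is a function of $\pi(\tilde x)$, and $\tilde x+\tilde y$ is a function of $\pi(\tilde x)+\pi(\tilde y)$. Hence $\|\widetilde F_2\|_\Box\le\|F_2\|_\Box+O(W/H)$, which finishes the proof.
\end{proof}

We use Weyl's inequality in the following standard form; see \cite[Section 4]{GT}. If $|\E_{n\in[N]}e(\theta P(n))|\ge\delta$ and $N\ge C\delta^{-C}$, then $\|q\theta\|\lesssim\delta^{-C}N^{-d}$ for some positive integer $q\lesssim\delta^{-C}$. In particular,
\begin{equation}\label{gauss}
|\E_{r\bmod q}\,e(aP(r)/q)|\lesssim q^{-c}\qquad\text{when }(a,q)=1.
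\end{equation}

\begin{lemma}\label{fourier}
Let $W=W_Q$ and $N\ge W^4$. For every interval $I\subseteq\Z$ and every real $\theta$,
\[
\Big|\sum_{m\in I}(\sigma_N-\sigma_N^W)(m)e(m\theta)\Big|\lesssim Q^{-c}.
\]
\end{lemma}

\begin{proof}
It suffices to treat half-lines $\{m<m_1\}$. There the two measures agree, up to $O(W^2/N)$ in $\ell^1$, with $(N'/N)\sigma_{N'}$ and $(N'/N)\sigma_{N'}^W$ for some $0\le N'\le N$. The case $N'<W^3$ is trivial. So we may take $I=\Z$, provided we assume only $N\ge W^3$.

Write $\theta=a/W+\xi$ with $|\xi|\le1/(2W)$. If $|\xi|\le Q/H$, then summation by parts shows that both Fourier transforms equal
\[
\E_{r\bmod W}\,e(aP(r)/W)\int_0^1e(\xi Ht^d)\,dt+O(QW/N).
\]
Now let $|\xi|>Q/H$. Every $q\le Q$ divides $W$, so Weyl's inequality shows that the transform of $\sigma_N$ is $O(Q^{-c})$. For $\sigma_N^W$ put $m_0=\lceil1/|\xi|\rceil$. The terms with $m<m_0$ have total mass $O((m_0/H)^{1/d}+W^2/N)$. Summation by parts in each residue class modulo $W$ bounds the remaining terms by $O(\kappa_N(m_0)/|\xi|)=O((m_0/H)^{1/d})$. Since $m_0/H\lesssim1/Q$, the lemma follows.
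\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
We may assume that $Q$ is large. Let $\delta$ be as in Lemma~\ref{control} and put $\sigma=\sigma_N-\sigma_N^W$. We claim that $|\Lambda_\sigma(F_0,F_1,F_2)|\le\delta$ for all $F_0,F_1,F_2$.

Suppose not. Following \cite{KKL}, we pass to the dual function
\[
\Psi(x,y)=1_{[0,H)^2}(x,y)\sum_m\sigma(m)F_0(x,y-m)F_1(x+m,y-m).
\]
We have $|\Psi|\le3$, and the Cauchy--Schwarz inequality gives $\Lambda_\sigma(F_0,F_1,\overline\Psi/3)\ge\delta^2/3$. By Lemma~\ref{control}, $\|\Psi\|_\Box\ge\exp(-\sqrt{\log Q})$. On the other hand, for any $b_1,b_2$ bounded by one,
\[
\sum_{x,y}\Psi(x,y)b_1(x)b_2(x+y)=\sum_y\sum_{x,m}\sigma(m)1_{[-y,H-y)}(m)u_y(x)v_y(x+m),
\]
where $u_y(x)=F_0(x,y)b_1(x)$ and $v_y(x)=F_1(x,y)b_2(x+y)$. By Plancherel's theorem and Lemma~\ref{fourier}, this is $O(Q^{-c}H^2)$. This contradiction proves the claim.

Let $\epsilon=\delta^{1/3}$ and $z\in X$. On $[0,H)^2$ take $F_1(x,y)=f(T^xS^yz)$ and $F_2(x,y)=g(T^xS^yz)$. Let $F_0(x,y)$ be the sign of $(A_N-A_N^W)(T^xS^yz)$ on $[0,\epsilon H)^2$, and zero elsewhere. Both $\sigma_N$ and $\sigma_N^W$ give mass $O(\epsilon)$ to the complement of $[0,(1-\epsilon)H)$. Integrating the claim in $z$ therefore gives $\epsilon^2\|A_N-A_N^W\|_{L^1_\mu}\lesssim\delta+\epsilon^3$, as required.
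\end{proof}

We record the arithmetic consequence needed for the maximal inequality.

\begin{lemma}\label{arith}
There is an even integer $p=p(P)$ with the following property. Let $W=W_Q$ divide $V$, and put $\nu=\rho_V-\rho_W$. For $\Phi\colon(\Z/V\Z)^2\to[-1,1]$ and $b\in\Z/V\Z$, let $K^b(a,r)=\nu(r-a-b)\Phi(a,r)$. Then
\[
\E_b\|K^b\|_{S^p}^p\lesssim\exp(-(\log Q)^c).
\]
\end{lemma}

\begin{proof}
Let $v_b\colon\Z/V\Z\to[-1,1]$ be arbitrary. Apply Proposition~\ref{compare} to the two coordinate shifts on $(\Z/V\Z)^2$, with $f(a,b)=v_b(a+b)$ and $g(a,b)=\Phi(a,a+b)$. As $N\to\infty$, the difference $(A_N-A_N^W)(a,b)$ tends to $K^bv_b(a)$. Hence
\[
\E_b\|K^b\|_{L^\infty\to L^1}\lesssim\exp(-(\log Q)^c).
\]
Put $\rho=\rho_V+\rho_W$, so that $|\nu|\le\rho$. Consider a product of $s$ factors, each equal to $K^b$ or to its adjoint. Its kernel is dominated by a convolution of $s$ translates and reflections of $\rho$. By \eqref{gauss} it is at most
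\[
\sum_\alpha|\widehat\rho(\alpha)|^s\lesssim_s\sum_{q\ge1}q^{1-cs}.
\]
Fix $s$ for which this series converges, and let $p=2s+2$. Then
\[
\|K^b\|_{S^p}^p=\E_{a'}\E_{a,r}K^b(a,r)\,\Xi_1(r,a')\,\Xi_2(a',a),
\]
where $\Xi_1$ and $\Xi_2$ are products of $s$ and $s+1$ factors. Both are bounded, so $\|K^b\|_{S^p}^p\lesssim\|K^b\|_{L^\infty\to L^1}$.
\end{proof}

\section{A decomposition valid at all scales}\label{decomp}

In this section all functions are real and all constants are absolute. Let $k,n\in\N$, $L=k2^n$ and $\Z_L=\Z/L\Z$. For $0\le j\le n$, the \emph{intervals of level $j$} are the $2^j$ consecutive intervals of length $k2^{n-j}$ which partition $[0,L)$. Let $J_j(w)$ be the one containing $w$. Put $\ip uv_J=\E_{w\in J}u(w)v(w)$ and $\|u\|_J^2=\ip uu_J$. For $F\colon\Z_L^2\to\mathbb R$ write $F_x=F(x,\cdot)$.

\begin{theorem}\label{structure}
For every $0<\epsilon<1/2$ there is an integer $D\le\exp(\epsilon^{-C})$ with the following property. For every $G\colon\Z_L^2\to[-1,1]$ there are sets $B_{t,x}\subseteq\Z_L$ and numbers $\gamma_t(x,y,j)\in[-1,1]$, with $t\in[D]$, such that:
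\begin{enumerate}
\item[(i)] each sequence $j\mapsto\gamma_t(x,y,j)$ changes its value at most $D$ times;
\item[(ii)] for every $F\colon\Z_L^2\to[-1,1]$,
\[
\E_{x,y}\max_{0\le j\le n}\Big|\ip{F_x}{G_y}_{J_j(x+y)}-\sum_{t=1}^D\gamma_t(x,y,j)\ip{F_x}{1_{B_{t,x}}}_{J_j(x+y)}\Big|\le\epsilon.
\]
\end{enumerate}
\end{theorem}

The important points are that $D$ does not depend on $k$ or $n$, and that the sets and coefficients do not depend on $F$.

Fix $G$. A \emph{square} is a product $R=I\times J$ of two intervals of the same level, and $|R|$ is its cardinality. A square of level less than $n$ has four children. The \emph{path} of $(x,w)$ is the sequence $R_j(x,w)=J_j(x)\times J_j(w)$. Expectations over paths refer to uniform $(x,w)$.

The \emph{shadows} of $I\times J$ are the squares $I'\times J$ for which $I'$ meets $J-I$. We use three elementary facts:
\begin{itemize}
\item a square has at most two shadows, and is a shadow of at most two squares;
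\item a shadow of a child of $R$ is a child of a shadow of $R$;
\item if $(x,x+y)\in R$, then $(y,x+y)$ lies in a shadow of $R$.
\end{itemize}
A function $u$ is \emph{$(\lambda,q)$-light} on $I'\times J$ if $|\ip u{G_y}_J|\le\lambda$ for all but a proportion at most $1/q$ of the points $y\in I'$.

The first lemma supplies a short list of test functions which detects lightness on every square.

\begin{lemma}\label{lists}
Let $0<\delta\le1/32$ and $q\ge1$. To each square $R=I\times J$ one can attach a finite list $\mathcal D(R)$ of functions $J\to[-1,1]\cap\delta^3\Z$ such that:
\begin{enumerate}
\item[(a)] the list of a child begins with the restrictions of the list of its parent;
\item[(b)] $\E_{x,w}|\mathcal D(R_n(x,w))|\le128\,q\delta^{-2}$;
\item[(c)] if $|u|\le2$ and $|\ip u\psi_J|\le\delta^3$ for all $\psi\in\mathcal D(R)$, then $u$ is $(\delta,q)$-light on every shadow of $R$.
\end{enumerate}
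\end{lemma}

\begin{proof}
We first construct auxiliary lists $\mathcal D'$, from the top level down. The square $I'\times J$ inherits the list of its parent, or the empty list at the top level. Suppose that some $u$ with $|u|\le2$ has $|\ip u\psi_J|\le\delta^3$ for all $\psi$ in the current list, but is not $(\delta,q)$-light on $I'\times J$. Then we append the function $\psi_0$ obtained by rounding $u/2$ towards zero to $\delta^3\Z$. We repeat until no such $u$ exists.

To count these steps, define
\[
\mathcal P_y=\max_{(c_\psi)}\Big\{2\ip{G_y}v_J-\|v\|_J^2-\frac\delta4\sum_\psi|c_\psi|\Big\},\qquad v=\sum_\psi c_\psi\psi,
\]
where $\psi$ runs over the current list. Then $0\le\mathcal P_y\le1$, and a maximizer has $\sum_\psi|c_\psi|\le4/\delta$. If $|\ip u{G_y}_J|>\delta$, then for the maximizing $v$,
\[
|\ip{G_y-v}{\psi_0}_J|\ge\frac\delta2-\delta^3-\frac4\delta\cdot\frac{3\delta^3}2\ge\frac\delta4.
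\]
Adding $\pm(\delta/8)\psi_0$ to $v$ raises $\mathcal P_y$ by at least $\delta^2/64$. No $\mathcal P_y$ decreases, so each step raises $\E_{y\in I'}\mathcal P_y$ by at least $\delta^2/(64q)$.

For fixed coefficients, the expression in braces is an average over $w\in J$. Hence $\E_{y\in I'}\mathcal P_y$ does not decrease on average when we pass to the four children. So the procedure terminates, and the expected number of steps along a path is at most $64q\delta^{-2}$.

Now let $\mathcal D(R)$ consist of the list inherited from the parent of $R$, followed by the functions newly appended to $\mathcal D'$ at the shadows of $R$. By induction, $\mathcal D(R)$ contains $\mathcal D'(R')$ for every shadow $R'$ of $R$. This gives (a) and (c). Part (b) holds because a square is a shadow of at most two squares.
\end{proof}

The second lemma passes from lightness at each scale to a maximal estimate. A \emph{label} is a family of disjoint squares $I_0\times J_0$, called its \emph{birth squares}, together with a function $J_0\to[-2,2]$ for each of them. On a square contained in a birth square, the function of the label is the restriction of that function.

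\begin{lemma}\label{crossing}
Let $0<\lambda\le1$, $q\ge2$, $h\ge1$, and let $\mathcal U$ be a finite set of labels. Suppose that some pairs $(x,J)$ are assigned a label in $\mathcal U$. For such a pair, with $J$ of level $j$, assume that $J_j(x)\times J$ lies in a birth square of the label, and that the function $u_{x,J}$ of the label is $(\lambda,q)$-light on its shadows. Assume also that, for every $(x,w)$, the levels $j$ at which $(x,J_j(w))$ is labelled form at most $h$ intervals of constant label. Then the proportion of $(x,y)$ for which
\[
|\ip{u_{x,J}}{G_y}_J|>2\lambda\quad\text{for some labelled $(x,J)$ with $x+y\in J$}
\]
is $O\big(h\log(q|\mathcal U|)/(q\lambda)\big)$.
\end{lemma}

\begin{proof}
Fix a label, one of its birth squares $R_0=I_0\times J_0$, and the corresponding function $u$. ``Light'' will mean that $u$ is $(\lambda,q)$-light. For each $y$, the numbers $m_y(J)=\ip u{G_y}_J$, $J\subseteq J_0$, form a martingale bounded by $2$. Say that $y$ \emph{crosses at $J$} if $|m_y|$, read along the intervals from $J_0$ down to $J$, completes an upcrossing of $[\lambda,2\lambda]$ at $J$.

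Let $\zeta(I'\times J)$ be the proportion of $y\in I'$ which cross at $J$. For $R\subseteq R_0$, let $Z(R)$ be the sum of $\zeta$ over the shadows of $R$. Define $Z$ in this way inside every birth square of the label, and put $Z=0$ on all other squares. Doob's upcrossing inequality gives
\begin{equation}\label{total}
\E_{x,w}\sum_jZ(R_j(x,w))\le8/\lambda.
\end{equation}

\emph{Step 1.} Let $R'$ be a light square inside a shadow of $R_0$. Let $\mathcal T$ be the set of squares which can be reached from $R'$, including $R'$, by descending through light squares. We claim that
\begin{equation}\label{carleson}
\sum_{R''\in\mathcal T}|R''|\,\zeta(R'')\le\frac{12}{q\lambda}|R'|.
\end{equation}
Cut $\mathcal T$ into subtrees as follows. Starting from a root, descend until reaching a square which has level $n$ or has a child that is not light. Such a square is a leaf, and its light children are new roots.

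The leaves of a subtree partition its root and are light. For $(y,w)$ uniform in the root, the mean of $(|m_y|-\lambda)_+$ at the leaf is therefore at most $2/q$. So the expected number of upcrossings from root to leaf is at most $2/(q\lambda)$. There is at most one further crossing in the subtree, begun above the root, and this requires $|m_y|>\lambda$ at the root. Thus a subtree contributes at most $3/(q\lambda)$ times the size of its root.

Every root other than $R'$ has a sibling which is not light. These siblings are pairwise disjoint, and each serves at most three roots. So the roots have total size at most $4|R'|$, which proves \eqref{carleson}.

\emph{Step 2.} A \emph{run} of the label along a path is a maximal interval of levels $j$ such that $R_j$ lies in a birth square and all shadows of $R_j$ are light. Put $\theta=48/(q\lambda)$. Given $R_j$, with $j$ in a run, \eqref{carleson} shows that the expected sum of $Z(R_{j'})$ over the levels $j'\ge j$ of that run is at most $\theta$.

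We now use the standard energy argument \cite{Gar}. Expand an $s$-th power into ordered products and condition successively, starting from the last factor. With \eqref{total} this gives
\[
\E_{x,w}\sum_{\text{runs}}\Big(\sum_{j\in\text{run}}Z(R_j)\Big)^s\le s!\,\theta^{s-1}\frac8\lambda\le s!\,\theta^sq.
\]
Let $Z^*(x,w)$ be the largest sum over a run, for any label in $\mathcal U$. Taking $s=\lceil\log(q|\mathcal U|)\rceil$, we obtain
\[
\E_{x,w}Z^*\le(|\mathcal U|\,q\,s!)^{1/s}\theta\lesssim\theta\log(q|\mathcal U|).
\]

\emph{Step 3.} Call a labelled pair $(x,J)$ a \emph{start} if $J$ has level zero, or if $x$ and the parent of $J$ do not carry the same label. Suppose that $(x,y)$ is counted in the lemma. Then either $|m_y(J)|>\lambda$ at a start $(x,J)$ with $x+y\in J$, or $y$ crosses at a labelled $(x,J)$ with $x+y\in J$. In both cases we use the label of $(x,J)$.

For fixed $(x,J)$, with $J$ of level $j$, the first alternative holds for at most $2|J|/q$ values of $y$. The second holds for at most $|J|\,Z(J_j(x)\times J)$ values. Sum over $J$, divide by $L$, and average over $x$. Each interval of constant label lies in a run, so the result is at most $2h/q+h\,\E_{x,w}Z^*$.
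\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $\delta_0\le1/32$ be a small constant multiple of $\epsilon$. For $i\ge0$ put $\delta_i=2^{-i}\delta_0$ and $q_i=\delta_i^{-32}$, and let $\mathcal D_i$ be the lists of Lemma~\ref{lists} with these parameters.

Fix $x$ for the moment, and write $\mathcal D_i(J)=\mathcal D_i(J_j(x)\times J)$ for $J$ of level $j$. Let $\mathcal G_j$ be the algebra on $\Z_L$ generated by the intervals $J$ of level $j$ and, on each of them, by the functions in $\mathcal D_0(J)$. These algebras increase with $j$. Put $E_j=\E(F_x\mid\mathcal G_j)$. We first prove that
\begin{equation}\label{lightpart}
\E_{x,y}\max_j|\ip{F_x-E_j}{G_y}_{J_j(x+y)}|\lesssim\delta_0.
\end{equation}

\emph{Step 1: greedy approximation.} Define functions $E_J^*$ from the top level down, starting with $E_0$. An interval $J$ of level $j$ keeps the function of its parent, unless that function differs from $E_j$ by more than $\delta_0^3$ in $\|\cdot\|_J$. In that case we \emph{reset} $E_J^*=E_j$. By orthogonality of martingale increments, the expected number of resets along a path is at most $\delta_0^{-6}$. The function $\Phi_J=(F_x-E_J^*)/2$ is bounded by one, and $|\ip{\Phi_J}\psi_J|\le\delta_0^3$ for all $\psi\in\mathcal D_0(J)$.

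Put $v_{0,J}=0$. For $i\ge1$ construct $v_{i,J}\colon J\to[-1,1]$ as follows. Start with the function $v$ of the parent, or with $v=0$ at the top level and at a reset. While some $\psi\in\mathcal D_i(J)$ has $|\ip{\Phi_J-v}\psi_J|>\delta_i^3$, add $\pm\delta_i^3\psi$ to $v$, with the sign of that inner product, and truncate the result pointwise to $[-1,1]$.

Each such \emph{move} lowers $\|\Phi_J-v\|_J^2$ by at least $\delta_i^6$. This quantity is preserved on average when $J$ is halved, and it is at most one at the top level and after a reset. So the expected number of moves along a path is at most $\delta_i^{-6}(1+\delta_0^{-6})\le2\delta_i^{-12}$.

By Lemma~\ref{lists}(c), for every $i\ge0$ the function $\Phi_J-v_{i,J}$ is $(\delta_i,q_i)$-light on the shadows of $J_j(x)\times J$. Once $q_i>L$, there are no exceptional $y$ at all. Thus, whenever $x+y\in J$,
\begin{equation}\label{chain}
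\ip{\Phi_J}{G_y}_J=\sum_{i\ge0}\ip{u_{i,J}}{G_y}_J,\qquad u_{i,J}=v_{i+1,J}-v_{i,J}.
\end{equation}
Moreover $|u_{i,J}|\le2$, and $u_{i,J}$ is $(2\delta_i,q_i/2)$-light on the same shadows.

\emph{Step 2: one term of the series.} Fix $i$ and put $h=\delta_i^{-14}$. We label $(x,J)$ if two conditions hold:
\begin{itemize}
\item the total number of resets, and of moves for $v_i$ and $v_{i+1}$, down to and including $J$ is at most $h$;
\item the lists $\mathcal D_i(J)$ and $\mathcal D_{i+1}(J)$ have at most $\delta_i^{-36}$ members.
\end{itemize}
The pair $(x,x+y)$ is uniformly distributed. By Markov's inequality, all levels of its path are labelled except with probability $O(\delta_i^2)$.

For a labelled pair, record the moves since the last reset as two sequences of signed positions in the lists $\mathcal D_i$ and $\mathcal D_{i+1}$. Any such pair of sequences defines a label. Its birth squares are the maximal squares whose lists contain all the positions used. Its function is obtained by performing the recorded pointwise operations and subtracting the two results. By Lemma~\ref{lists}(a), the function of the label of $(x,J)$ is $u_{i,J}$.

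The set $\mathcal U$ of possible labels has $\log|\mathcal U|\lesssim h\log(1/\delta_i)$, and the labelled levels of a path form at most $h+1$ intervals of constant label. By Lemma~\ref{crossing}, we have $|\ip{u_{i,J}}{G_y}_J|\le4\delta_i$ for all $J\ni x+y$, except on a set of $(x,y)$ of proportion
\[
O\big(\delta_i^2+h^2\log(1/\delta_i)/(q_i\delta_i)\big)=O(\delta_i^2).
\]
Summing over $i$ in \eqref{chain}, and using $\|E_j-E_J^*\|_J\le\delta_0^3$, we obtain \eqref{lightpart}.

\emph{Step 3: the remaining term.} Let $t$ range over the sequences $(s_1,\dots,s_\ell)$ in $[-1,1]\cap\delta_0^3\Z$ with $0\le\ell\le\delta_0^{-36}$. Their number is $D_1\le\exp(\delta_0^{-C})$. Let $B_{t,x}$ be the set of $w$ such that $\mathcal D_0(R_n(x,w))$ has at least $\ell$ members, and the first $\ell$ take the values $s_1,\dots,s_\ell$ at $w$.

Fix $(x,y)$ and write $J_j=J_j(x+y)$. Call $t$ \emph{active} at level $j$ if $\mathcal D_0(J_j)$ has exactly $\ell$ members. The levels at which $t$ is active form an interval. If the list has at most $\delta_0^{-36}$ members, then the atoms of $\mathcal G_j$ in $J_j$ are the nonempty sets $B_{t,x}\cap J_j$ with $t$ active. Hence, with $0/0=0$,
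\[
\ip{E_j}{G_y}_{J_j}=\sum_{t\text{ active}}\frac{\alpha_t(j)}{\alpha_t'(j)}\ip{F_x}{1_{B_{t,x}}}_{J_j},\qquad
\alpha_t(j)=\ip{G_y}{1_{B_{t,x}}}_{J_j},\quad\alpha_t'(j)=\ip1{1_{B_{t,x}}}_{J_j}.
\]

Let $\theta=\delta_0/D_1$. Store the pair $(\alpha_t,\alpha_t')$ at the first active level, and update it whenever one coordinate has moved by more than $\theta$ from its stored value. Let $\gamma_t(x,y,j)$ be the ratio of the stored values while $t$ is active, and zero otherwise. Then $|\gamma_t|\le1$ and $|\gamma_t\alpha_t'-\alpha_t|\le2\theta$ at active levels. Since $|\ip{F_x}{1_{B_{t,x}}}_{J_j}|\le\alpha_t'(j)$, replacing the ratios by $\gamma_t$ changes the sum by at most $2\delta_0$.

It remains to count the updates. Let $I_0\times J_0$ be a maximal square whose list has at least $\ell$ members. The set $B_{t,x}\cap J_0$ is the same for all $x\in I_0$. So, for fixed $y$, the pair $(\alpha_t,\alpha_t')$ is a martingale in $w=x+y\in J_0$, and it has on average at most $2\theta^{-2}$ updates. At most $2|J_0|$ values of $y$ are relevant. These squares are disjoint, so the expected number of updates over all $(x,y)$ is at most $4\theta^{-2}$.

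Take $D=\lceil D_1\theta^{-2}/\delta_0\rceil$. Discard the pairs $(x,y)$ for which some $\gamma_t$ changes more than $D$ times, or for which the list $\mathcal D_0$ becomes longer than $\delta_0^{-36}$. They have proportion $O(\delta_0)$, and we set all $\gamma_t=0$ for them. Pad the index set with zero coefficients to have size $D$. Nothing in the choice of $B_{t,x}$ and $\gamma_t$ depends on $F$. Together with \eqref{lightpart}, this proves the theorem.
\end{proof}

\section{Schatten norm bounds}\label{schatten}

We use two classical facts, valid for $2\le p<\infty$ with constants independent of the dimensions. The first is Macaev's theorem on triangular truncation \cite{GK}: for any real numbers $j(a)$ and $j'(r)$,
\begin{equation}\label{tri}
\big\|K(a,r)1_{j(a)\ge j'(r)}\big\|_{S^p}\lesssim_p\|K\|_{S^p}.
\end{equation}
The second is the inequality of Pisier and Xu \cite{PX}. If $K_0,\dots,K_n$ is a matrix-valued martingale with differences $\Delta_j$, where $\Delta_0=K_0$, then
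\begin{equation}\label{px}
\E\|K_n\|_{S^p}^p\simeq_p\E\Big\|\Big(\sum_j\Delta_j^*\Delta_j\Big)^{1/2}\Big\|_{S^p}^p+\E\Big\|\Big(\sum_j\Delta_j\Delta_j^*\Big)^{1/2}\Big\|_{S^p}^p.
\end{equation}

\begin{lemma}\label{stopped}
Let $K_j$ be such a martingale. For each row $a$ let $\tau(a)\le n$ be a stopping time, and put $K_\tau(a,r)=K_{\tau(a)}(a,r)$. Then $\E\|K_\tau\|_{S^p}^p\lesssim_p\E\|K_n\|_{S^p}^p$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the projection onto the rows with $\tau(a)\ge j$. It is predictable, so $K_\tau$ is the final value of a martingale with differences $\Pi_j\Delta_j$. We have $\sum_j\Delta_j^*\Pi_j\Delta_j\le\sum_j\Delta_j^*\Delta_j$, which controls the first term in \eqref{px}. The second term involves the Schatten norm of the block row $(\Pi_0\Delta_0,\dots,\Pi_n\Delta_n)$. This is a triangular truncation of $(\Delta_0,\dots,\Delta_n)$, so \eqref{tri} controls it. Applying \eqref{px} to both martingales finishes the proof.
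\end{proof}

\begin{proposition}\label{twisted}
Let $2\le p<\infty$ and $0<\eta<1/2$. Let $\nu\colon\Z/V\Z\to\mathbb R$ satisfy $\E|\nu|\le2$ and
\[
\E_b\big\|\nu(r-a-b)\Phi(a,r)\big\|_{S^p}^p\le\eta^p\qquad\text{for all }\Phi\colon(\Z/V\Z)^2\to[-1,1].
\]
Then for all functions $F^{a,r},G^{b,r}\colon\Z_L^2\to[-1,1]$, indexed by $a,b,r\in\Z/V\Z$,
\[
\E_{a,b}\,\E_{x,y}\max_j\Big|\E_r\,\nu(r-a-b)\ip{F^{a,r}_x}{G^{b,r}_y}_{J_j(x+y)}\Big|\lesssim_p(\log(1/\eta))^{-c}.
\]
\end{proposition}

\begin{proof}
Apply Theorem~\ref{structure} with parameter $\epsilon$ to each $G^{b,r}$. We obtain sets $B^{b,r}_{t,x}$ and coefficients $\gamma_t^{b,r}$ which do not depend on $a$. The total error is at most $2\epsilon$. Fix $t\in[D]$ and put
\[
m_j(a,r)=\ip{F^{a,r}_x}{1_{B^{b,r}_{t,x}}}_{J_j(x+y)},\qquad K_j(a,r)=\nu(r-a-b)\,m_j(a,r).
\]
We must estimate the mean over $a,b,x,y$ of
\begin{equation}\label{term}
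\max_j\big|\E_rK_j(a,r)\,\gamma_t^{b,r}(x,y,j)\big|.
\end{equation}

For fixed $b$ and $x$, the point $w=x+y$ is uniform, and $K_j$ is a martingale in $w$. It consists of conditional expectations of the matrix
\[
\nu(r-a-b)\,F^{a,r}(x,w)\,1_{B^{b,r}_{t,x}}(w).
\]
The last factor multiplies columns by $0$ or $1$, which does not increase the Schatten norm. The middle factor does not depend on $b$. So the hypothesis gives
\begin{equation}\label{final}
\E_{b,x,y}\|K_n\|_{S^p}^p\le\eta^p.
\end{equation}

Let $\theta=\epsilon/D$. For each $a$ put $\tau_0(a)=0$, and let $\tau_{l+1}(a)$ be the first $j>\tau_l(a)$ such that
\[
\E_r|\nu(r-a-b)|\,|m_j(a,r)-m_{\tau_l(a)}(a,r)|^2>\theta^2.
\]
If there is no such $j$, put $\tau_{l+1}(a)=n$. By orthogonality, this inequality triggers at most $2\theta^{-2}$ stops on average. Hence there are at most $\theta^{-3}$ such stops, except with probability $2\theta$. On the exceptional event \eqref{term} is at most $2$.

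For fixed $b,x,y$, let $j(a)$ attain the maximum in \eqref{term}. Outside the exceptional event, the Cauchy--Schwarz inequality bounds \eqref{term} by
\[
2\theta+\sum_{0\le l\le\theta^{-3}}\big|\E_rK_{\tau_l}(a,r)\,\gamma_t^{b,r}(x,y,j(a))\big|.
\]
By Theorem~\ref{structure}(i), we can write $\gamma_t^{b,r}(x,y,j)=\sum_{s=0}^Dv_s(r)1_{j\ge j_s(r)}$ with $|v_s(r)|\le2$. Therefore \eqref{tri} gives
\[
\E_a\big|\E_rK_{\tau_l}(a,r)\,\gamma_t^{b,r}(x,y,j(a))\big|\le2\sum_{s=0}^D\big\|K_{\tau_l}(a,r)1_{j(a)\ge j_s(r)}\big\|_{S^p}\lesssim_pD\,\|K_{\tau_l}\|_{S^p}.
\]
This holds for each $b,x,y$, so $j(a)$ and $j_s(r)$ need not be stopping times. By Lemma~\ref{stopped} and \eqref{final}, the mean of \eqref{term} is $O_p(\theta+\theta^{-3}D\eta)$.

Summing over $t$ gives the bound $O_p(\epsilon+D^5\epsilon^{-3}\eta)$. Since $D\le\exp(\epsilon^{-C})$, we may take $\epsilon=(\log(1/\eta))^{-c}$ when $\eta$ is small. For other $\eta$ the assertion is trivial.
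\end{proof}

\section{Concluding the proof of Theorem \ref{main}}\label{concl}

It remains to prove Propositions~\ref{maximal} and~\ref{fixed}. For a $V$-periodic function $\nu$ with $\E|\nu|\le2$, put
\[
\mathcal A_M^\nu(z)=\frac1{VM}\sum_{0\le m<VM}\nu(m)\phi_z(m).
\]
Represent $x,y,w\in\Z_L$ in $[0,L)$, and $a,b,r\in\Z/V\Z$ in $[0,V)$. For $z\in X$ define
\[
F^{a,r}(x,w)=g\big(T^{Vx+a}S^{V(w-x)+r-a}z\big),\qquad
G^{b,r}(y,w)=f\big(T^{V(w-y)+r-b}S^{Vy+b}z\big).
\]
Their product is $\phi_{z'}(m)$, where $z'=T^{Vx+a}S^{Vy+b}z$ and $m=V(w-x-y)+r-a-b$.

Suppose that $0\le x,y<L/4$, and that $x+y$ is among the first $\lceil\epsilon M\rceil$ points of an interval $J$ of the grid of length $M\le L/4$. Then
\begin{equation}\label{transfer}
\E_r\,\nu(r-a-b)\ip{F^{a,r}_x}{G^{b,r}_y}_J=\mathcal A_M^\nu(z')+O(\epsilon+1/M).
\end{equation}

\begin{proof}[Proof of Proposition \ref{maximal}]
We may assume that $Q$ is large. Let $\nu=\rho_V-\rho_W$. By \eqref{smooth}, applied with modulus $V$ and noting that also $\rho_W\le V$, we may replace $\kappa_N$ by its averages over blocks of length $V$. The result is nonincreasing, so it is a convex combination of the uniform distributions on the intervals $[0,VM)$. The total weight of those with $M<V$ is at most $V^2/N$. Hence
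\begin{equation}\label{toM}
\sup_{N\ge V^4}|A_N^V-A_N^W|\le\sup_{M\ge V}|\mathcal A_M^\nu|+O(V^{-2}).
\end{equation}
By Lemma~\ref{arith}, Proposition~\ref{twisted} applies to $\nu$. It bounds the maximal expression there by $O(\Theta)$, where $\Theta=(\log Q)^{-c}$.

Let $k_0=\lceil\Theta^{-1/3}\rceil\le V$ and $\epsilon=1/k_0$. Every $M\ge V$ lies in $[k2^i,(k+1)2^i)$ for some $k_0\le k<2k_0$ and $i\ge0$. Then $\mathcal A_M^\nu=\mathcal A_{k2^i}^\nu+O(\epsilon)$.

Fix $k$ and $n\ge2$. For $z'\in X$ choose $i\le n-2$ maximizing $|\mathcal A^\nu_{k2^i}(z')|$. A proportion at least $\epsilon/16$ of all $(x,y)\in\Z_L^2$ satisfy the conditions for \eqref{transfer} with $M=k2^i$. Integrate the bound of Proposition~\ref{twisted} in $z$, and for each $a,b,x,y$ change variables from $z$ to $z'$. This gives
\[
\frac\epsilon{16}\int_X\Big(\max_{i\le n-2}|\mathcal A_{k2^i}^\nu|-C\epsilon\Big)_+\,d\mu\lesssim\Theta.
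\]
Let $n\to\infty$ and sum over the $k_0$ values of $k$. We obtain
\[
\Big\|\sup_{M\ge V}|\mathcal A_M^\nu|\Big\|_{L^1_\mu}\lesssim\epsilon+\epsilon^{-2}\Theta\lesssim\Theta^{1/3}.
\]
Together with \eqref{toM}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fixed}]
First take $V=1$ and $\nu=1$, and write $\mathcal A_M=\mathcal A_M^1$. For a finite sequence, let $\mathcal N_\lambda$ be the largest number of pairs $j_1<j_1'\le j_2<j_2'\le\cdots$ across each of which it changes by more than $\lambda$. A martingale bounded by one has $\E\mathcal N_\lambda\lesssim\lambda^{-2}$.

We claim that for all $\lambda,\xi>0$ there is $R$, independent of $k,n,F,G$, such that
\begin{equation}\label{jumps}
\mathcal N_\lambda\big((\ip{F_x}{G_y}_{J_j(x+y)})_{j}\big)\le R\quad\text{for all but a proportion $\xi$ of the pairs $(x,y)$.}
\end{equation}
Indeed, by Theorem~\ref{structure} with $\epsilon$ small, the approximation there has error at most $\lambda/4$ at all levels, outside a set of proportion $\xi/2$. Outside this set, each pair counted by $\mathcal N_\lambda$ has one of two properties. Either it spans one of the at most $D^2$ changes of the coefficients, or one of the $D$ sequences $\ip{F_x}{1_{B_{t,x}}}_{J_j(x+y)}$ changes across it by more than $\lambda/(2D)$. For fixed $x$ these sequences are martingales. Markov's inequality now gives \eqref{jumps}.

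Fix $k$. Suppose that $\limsup_i\mathcal A_{k2^i}-\liminf_i\mathcal A_{k2^i}>3\lambda$ on a set $X_0$ of positive measure. Take $\xi=\mu(X_0)/100$, and let $R$ be as in \eqref{jumps}. Choose $s$ so large that the error in \eqref{transfer} is at most $\lambda$ when $\epsilon=2^{-s}$ and $M\ge2^s$.

Let $R'$ be large, and then let $n$ be sufficiently large. For all $z'$ in a subset of $X_0$ of measure at least $\mu(X_0)/2$, there are $R'$ successive pairs of indices in $[s,n-2]$ across which $\mathcal A_{k2^i}(z')$ changes by more than $3\lambda$. We may take all these indices at least $s$ apart.

For $x,y$ uniform in $[0,L/4)$, the binary digits of $\lfloor(x+y)/k\rfloor$ in positions below $n-2$ are independent and uniform. If the digits in positions $i-s,\dots,i-1$ vanish, then \eqref{transfer} applies with $M=k2^i$ and $\epsilon=2^{-s}$. So it applies at both indices of a given pair with probability at least $4^{-s}$, and the digit conditions for different pairs are independent. If $R'$ is large enough, it applies to more than $R$ pairs with probability at least $1/2$.

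Changing variables from $z$ to $z'$ as before, we find that the inequality in \eqref{jumps} fails on a set of $(z,x,y)$ of measure at least $\mu(X_0)/64$. This contradicts the choice of $\xi$. Thus $\mathcal A_{k2^i}$ converges almost everywhere for every $k$. All these limits equal the limit in norm, which exists by \cite{CL}. Comparing $M$ with a nearby $k2^i$, where $k_0\le k<2k_0$ and $k_0$ is large, shows that the full sequence $\mathcal A_M$ converges almost everywhere.

Now apply this to $T^W$ and $S^W$, with the functions $f\circ T^r$ and $g\circ S^r$ for $0\le r<W$. It follows that $M^{-1}\sum_{0\le m<M}\rho_W(m)\phi_z(m)$ converges almost everywhere. Since $\kappa_N$ is nonincreasing, $A_N^W$ is a convex combination of these averages. The weight of each fixed $M$ is at most $M/N$, which tends to zero. Hence $A_N^W$ converges almost everywhere, which completes the proof of Theorem~\ref{main}.
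\end{proof}

\end{document}
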